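\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{Topological entropy of pseudo-automorphisms in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a pseudo-automorphism of a smooth complex projective threefold, with $\lambda_1(f)\geq\lambda_2(f)$ and $\lambda_1(f)>1$. We prove that the topological entropy of $f$ is $\log\lambda_1(f)$, unless a Green $(2,2)$ current of $f$ has mass on a curve. The case $\lambda_1(f)=\lambda_2(f)$ is included, and no energy condition is assumed. As an application, we prove the Gromov--Yomdin formula for every birational selfmap of a very general Calabi--Yau threefold of Wehler type. We also show that the exception cannot be removed: an iterated blowup of $\mathbb P^3$ carries a pseudo-automorphism with $\lambda_1=\lambda_2=2+\sqrt3$ and zero topological entropy.
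\end{abstract}
\maketitle

\section{Introduction}

Our subject is the relation between entropy and degree growth for pseudo-automorphisms of threefolds. Let $X$ be a smooth complex projective threefold. A pseudo-automorphism of $X$ is a birational map $f:X\dashrightarrow X$ which is an isomorphism in codimension $1$. We write $I^+$ and $I^-$ for the indeterminacy sets of $f$ and $f^{-1}$, and $\lambda_1(f),\lambda_2(f)$ for the dynamical degrees. Every birational selfmap of a Calabi--Yau threefold is a pseudo-automorphism.

When $f$ is an automorphism, the theorems of Gromov \cite{G1} and Yomdin \cite{Y} give
\begin{equation}\label{GY}
h_{top}(f)=\log\max\{\lambda_1(f),\lambda_2(f)\}.
\end{equation}
For rational maps, Dinh and Sibony \cite{DS2} proved that the entropy is at most the logarithm of the largest dynamical degree. Equality can fail (Guedj \cite{Gu}; see also \cite{Fr}). The known lower bounds rest on quantitative control of how closely orbits approach the indeterminacy set. Examples are the condition of Bedford--Diller \cite{BD}, used by Dujardin \cite{Du} on surfaces, and the hypothesis (H) of De Th\'elin--Vigny \cite{DV}. Such control has been obtained mainly for maps with one strictly dominant dynamical degree (see \cite{DV,LZ}). However, many pseudo-automorphisms, such as those in \cite{BCK} and \cite{CO}, have $\lambda_1(f)=\lambda_2(f)$.

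Truong \cite{T1} started an approach which applies to these maps as well. He defined a pushforward $f_*$ on differences of positive closed $(2,2)$ currents which is compatible with cohomology and with iteration. When $\lambda_1(f)^2>\lambda_2(f)$, he constructed a Green $(1,1)$ current $T^+$ and a Green $(2,2)$ current $T^-$, and proposed $T^+\wedge T^-$ as an invariant measure. Here a \emph{Green $(2,2)$ current} is a non-zero positive closed $(2,2)$ current $T$ with $f_*T=\lambda_1(f)T$.

Our first result shows that these currents detect every failure of (\ref{GY}). Since $\lambda_2(f)=\lambda_1(f^{-1})$, we may assume $\lambda_1(f)\geq\lambda_2(f)$. Let $\mathcal O(f)$ be the set consisting of the irreducible curves in $I^-$ and their successive strict transforms under $f$. If $C$ is a curve then $f^n_*C$ is a $1$-cycle, and we denote by $m_n(C,\Gamma)$ its coefficient along a curve $\Gamma$.

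\begin{theorem}\label{Main}
Let $f$ be a pseudo-automorphism of a smooth projective threefold, with $\lambda=\lambda_1(f)\geq\lambda_2(f)$ and $\lambda>1$. Assume one of the following conditions.

a) No Green $(2,2)$ current of $f$ has mass on a curve.

b) For all $C\in\mathcal O(f)$ and all curves $\Gamma\subset I^-$,
$$\lim_{N\to\infty}\frac1N\sum_{n=1}^N\lambda^{-n}|m_n(C,\Gamma)|=0.$$

c) $f^n(I^-)\cap I^+=\emptyset$ for all $n\geq0$.

Then $h_{top}(f)=\log\lambda$. Moreover, $f$ has invariant probability measures with no mass on curves and with entropy arbitrarily close to $\log\lambda$.
\end{theorem}

Remarks:

1) Each of a) and c) implies b).

2) Conditions b) and c) are algebraic. They allow the orbit of $I^-$ to approach $I^+$ arbitrarily fast.

Next we consider smooth hypersurfaces of multidegree $(2,2,2,2)$ in $(\mathbb P^1)^4$, the Calabi--Yau threefolds of Wehler type. Cantat and Oguiso \cite{CO} showed that a generic one has no non-trivial automorphism, while its birational group is the free product of four groups of order $2$. This group preserves a Lorentzian form on the Picard group, so all of its elements have $\lambda_1=\lambda_2$.

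\begin{theorem}\label{Wehler}
Let $X\subset(\mathbb P^1)^4$ be a very general hypersurface of multidegree $(2,2,2,2)$. Then $h_{top}(f)=\log\lambda_1(f)$ for every birational selfmap $f$ of $X$.
\end{theorem}

Pseudo-automorphisms with $\lambda_1>1$ are often said to have positive entropy. For the topological entropy, this is false in general.

\begin{theorem}\label{Zero}
There is a threefold $X$, obtained from $\mathbb P^3$ by successive blowups along smooth rational curves, on which
$$f(x,y,t)=(y,\,-x+y^{-4},\,t+1)$$
is a pseudo-automorphism with $\lambda_1(f)=\lambda_2(f)=2+\sqrt3$ and $h_{top}(f)=0$.
\end{theorem}

Remarks:

1) This map satisfies $\lambda_1(f)^2>\lambda_2(f)$. Hence, in the generality of \cite{T1}, no definition of $T^+\wedge T^-$ can always give an invariant measure of positive entropy.

2) The use of a translation to push all orbits to infinity comes from Guedj's example \cite{Gu}. The additional difficulty here is that no hypersurface may be contracted.

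The idea behind Theorems \ref{Main} and \ref{Wehler} is the following. We iterate a curve, and at each step we discard the part which comes close to $I^+$. By Yomdin's theory, the area of what survives grows at most at the rate $e^{h_{top}(f)}$. If this rate is less than $\lambda$, then an energy identity for the cutoff functions gives a closed current with an eigenvalue slightly less than $\lambda$. Intersection theory forces this current to be a sum of curves, and the same identity shows that these curves reproduce themselves under $f_*$ at a rate close to $\lambda$.

Section 2 contains background material. The currents are constructed in Section 3 and analyzed in Section 4. The three theorems are proved in Section 5, and Section 6 lists questions which remain open.

\section{Preliminaries}

Throughout, $f$ is a pseudo-automorphism of $X$ with $\lambda=\lambda_1(f)\geq\lambda_2(f)$ and $\lambda>1$. Curves and surfaces are irreducible. We fix a very ample class $H$ and a K\"ahler form $\omega$ in it. Degrees and masses are taken with respect to $H$.

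The map $f:X\setminus I^+\to X\setminus I^-$ is an isomorphism. The total image of a point of $I^+$ is a connected union of curves in $I^-$, and similarly for $f^{-1}$. In particular $I^\pm$ are unions of curves.

\subsection{Dynamical degrees}

Let $H_n$ be the pullback of $H$ by $f^n$, regarded as a nef class on any model on which $f^n$ is holomorphic. Intersection numbers of such classes are computed on a common model, and they do not change when all indices are shifted. We have $(H_n\cdot H^2)^{1/n}\to\lambda$ and $(H_{-n}\cdot H^2)^{1/n}\to\lambda_2(f)$.

We use the following known results.
\begin{itemize}
\item If $A,B$ are nef classes on a threefold and $A^3>3A^2\cdot B$, then $A-B$ is big (Siu's inequality, \cite[Theorem 2.2.15]{La}).
\item Since $\lambda^2>\lambda_2(f)$, the number $\lambda$ is a simple eigenvalue of $f^*$ on $H^{1,1}(X)$, and all other eigenvalues have smaller modulus \cite{T2}.
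\item If $\varphi:X\dashrightarrow B$ is dominant and $\varphi\circ f=\sigma\circ\varphi$, then $\lambda=\max\{\lambda_1(\sigma),\lambda_1(f|\varphi)\}$, where $\lambda_1(f|\varphi)$ is the relative dynamical degree \cite{DN}. If $\dim B\geq2$, this gives $\lambda=\lambda_1(\sigma)$. If $\dim B=1$, it shows that the degrees of the images of a very general hyperplane section of a very general fiber grow at the rate $\lambda$.
\end{itemize}

\subsection{Pushforward of currents}

Currents have bidimension $(1,1)$ unless stated otherwise, and we identify a curve with its current of integration. Let $\mathcal D$ be the space of differences of positive closed currents on $X$. For $T\in\mathcal D$, let $T_C$ be the coefficient of the curve $C$ in the Siu decomposition of $T$. If $b$ is a function on a set of curves, we extend it by zero and put
$$b(T)=\sum_Cb(C)\,T_C.$$

The \emph{strict transform} $f_\bullet T$ is the extension by zero of the image of $T|_{X\setminus I^+}$. Strict transforms of positive closed currents by birational maps have finite mass \cite{DS1}, and they are closed by the Skoda--El Mir theorem. We write $f_\bullet^n$ for the $n$-th iterate of $f_\bullet$. A curve $C$ is \emph{slow} if
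$$\limsup_{n\to\infty}\,(\deg f^n_\bullet C)^{1/n}<\lambda.$$
This includes the case where $f^n_\bullet C=0$ for some $n$.

By \cite[Theorem 1]{T1}, the usual pushforward of smooth closed forms extends to an operator $f_*$ on $\mathcal D$ with $(f^n)_*=(f_*)^n$. It is continuous along weakly convergent sequences $T_j^+-T_j^-$, where the $T_j^\pm$ are positive closed of bounded mass. By \cite{DS1}, every positive closed $T$ is such a limit with $T_j^\pm$ smooth and $\|T_j^\pm\|\leq\mathrm{const}\,\|T\|$. It follows that $f_*T-f_\bullet T$ is supported in $I^-$, and hence is a real $1$-cycle.

\begin{lemma}\label{Dominate}
There is a constant $K$ with the following property. For every curve $C$ there is a current $P\in\mathcal D$ such that, for all $n\geq0$ and all curves $\Gamma$,
$$f^n_*P\geq|m_n(C,\Gamma)|\,\Gamma,\qquad \|f^n_*P\|\leq K\lambda^n\deg C.$$
\end{lemma}
\begin{proof}
Regularize $C$ as above, and let $P^\pm$ be limits of $T_j^\pm$ along a subsequence. Then $C=P^+-P^-$, and $f^n_*P^\pm\geq0$ by continuity. Take $P=P^++P^-$. The mass bound holds because $(f^n)^*$ has norm $O(\lambda^n)$ on $H^{1,1}(X)$.
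\end{proof}

Let $\pi:Z\to X$ be a composition of blowups with smooth centers over $I^+$, such that $g=f\circ\pi$ is holomorphic. Its exceptional set is $\mathcal E=\pi^{-1}(I^+)=g^{-1}(I^-)$. If $S$ is a positive closed current on $Z$, then $g_*S-f_*\pi_*S$ is a cycle supported in $I^-$.

\begin{lemma}\label{Eb}
For every real function $b$ on the curves of $I^-$, there is an $\mathbb R$-divisor $E_b$ supported in $\mathcal E$ such that
$$b(g_*S-f_*\pi_*S)=-E_b\cdot S$$
for all positive closed currents $S$ on $Z$.
\end{lemma}
\begin{proof}
The set $I^-$ is a deformation retract of a neighborhood. Hence there is a smooth $2$-form $\beta$ on $X$, closed near $I^-$, with $\int_\Gamma\beta=b(\Gamma)$ for all $\Gamma\subset I^-$. The form $g^*\beta$ is closed on $\pi^{-1}(V)$ for some neighborhood $V$ of $I^+$. The group $H^2(\pi^{-1}(V),\mathbb R)$ is spanned by $\pi^*H^2(V,\mathbb R)$ and the classes of the exceptional divisors. Using a cutoff function, we can therefore write on all of $Z$
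$$g^*\beta=\pi^*\beta'-\Theta_b+d\alpha.$$
Here $\beta'$ and $\alpha$ are smooth, and $\Theta_b$ is a smooth closed form representing an exceptional divisor $E_b$. Thus $\langle g_*S,\beta\rangle=\langle\pi_*S,\beta'\rangle-E_b\cdot S$.

Applying the same identity to $\pi^*T$, with $T$ smooth and closed, gives $\langle f_*T,\beta\rangle=\langle T,\beta'\rangle$. By continuity this holds for all $T\in\mathcal D$. Take $T=\pi_*S$ and subtract.
\end{proof}

\subsection{Entropy and growth of area}

Let $\widehat X\subset X^{\mathbb N}$ be the closure of the set of forward orbits which avoid $I^+$. The topological entropy $h_{top}(f)$ is the entropy of the shift on $\widehat X$. Equivalently, it is the growth rate of the number of separated orbits \cite{Fr,Gu}.

Let $h(f)$ be the supremum of the entropies of the $f$-invariant probability measures with no mass on curves, with $h(f)=0$ if there are none. By the variational principle and \cite{DS2},
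$$h(f)\leq h_{top}(f)\leq\log\lambda.$$
Pseudo-automorphisms are isomorphisms outside finitely many curves. Therefore $h(f^M)=Mh(f)$, and $h(f)$ is invariant under conjugation by pseudo-automorphisms.

The next lemma is a variant of the estimate of De Th\'elin--Vigny \cite[Chapter 2]{DV}, which builds on Bedford--Smillie \cite{BS}.

\begin{lemma}\label{Area}
Let $\delta_n\in(0,1]$ satisfy
\begin{equation}\label{UI}
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\sum_{n<N,\ \delta_n<\delta}\log\frac1{\delta_n}=0.
\end{equation}
Let $L$ be a curve, and let $L_N$ be the set of $x\in L$ such that $\operatorname{dist}(f^n(x),I^+)\geq\delta_n$ for $0\leq n<N$. Then
$$\limsup_{N\to\infty}\frac1N\log\operatorname{area}f^N(L_N)\leq h(f).$$
\end{lemma}
\begin{proof}
Fix $\epsilon\in(0,1)$, and let $p_N$ be the largest cardinality of an $(N,\epsilon)$-separated subset of $L_N$. The proof of the variational principle \cite[Theorem 8.6]{W} gives a shift-invariant measure on $\widehat X$ with entropy at least $\limsup\frac1N\log p_N$. It is a limit of averages along these orbits, so by (\ref{UI}) its marginal has no mass on $I^+$. It therefore comes from an $f$-invariant measure of the same entropy. An ergodic component which has mass on a curve is carried by a periodic orbit or by a cycle of curves, and so has zero entropy. Hence $\limsup\frac1N\log p_N\leq h(f)$.

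Fix integers $s,M\geq1$, and put
$$\rho_i=\prod_{iM\leq n<(i+1)M}c\,\delta_n^A,\qquad \epsilon_i=\min\{\epsilon,\rho_i\}.$$
The derivative of $f$ is bounded by a negative power of the distance to $I^+$. We can thus choose $c$ and $A$, independently of $M$, so that the following holds. For $x\in L_N$ and $j\leq\min\{M,N-iM\}$, the map $f^j$ is holomorphic on the ball of radius $10\rho_i$ about $f^{iM}(x)$, and sends this ball into a chart of a fixed finite atlas.

We can cover $L_N$ by at most $p_N\prod_{i\leq N/M}(C\epsilon/\epsilon_i)^6$ sets whose image under $f^{iM}$ has diameter at most $\epsilon_i$ for every $i$. To each of them we apply Yomdin's lemma (\cite[\S3.5]{G2}, \cite[\S2.2]{DV}). It says that a map whose derivatives of orders $1,\dots,s$ are bounded by $R\geq1$ sends a piece of real surface of $C^s$-size at most $1$ to a set whose intersection with a unit ball is covered by $C_sR^{2/s}$ such pieces. Rescale by $1/\epsilon_i$ at time $iM$. By Cauchy's estimates, the lemma applies to the $i$-th copy of $f^M$ with $R=C_s/(\rho_i\rho_{i+1})$. This gives
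$$\operatorname{area}f^N(L_N)\leq\mathrm{const}\cdot p_N\prod_{i\leq N/M}C_s'\,(\epsilon/\epsilon_i)^6(\rho_i\rho_{i+1})^{-2/s}.$$

By (\ref{UI}), $\limsup\frac1N\sum_i\log(1/\rho_i)$ is bounded independently of $M$. For fixed $M$, (\ref{UI}) also shows that $\limsup\frac1N\sum_i\log(\epsilon/\epsilon_i)$ tends to $0$ with $\epsilon$. We conclude by letting $\epsilon\to0$, then $M\to\infty$, and then $s\to\infty$.
\end{proof}

\begin{lemma}\label{Fibered}
Let $\varphi:X\to B$ be a holomorphic map onto a smooth curve with $\varphi\circ f=\sigma\circ\varphi$. If $\sigma$ preserves a smooth area form, then $h(f)=\log\lambda$.
\end{lemma}
\begin{proof}
If $x\in I^+$, then the fiber over $\sigma(\varphi(x))$ contains a curve of $I^-$. Hence $\varphi(I^+)$ is finite. By Birkhoff's theorem, for almost every $t\in B$ the numbers $\delta_n=\min\{1,c\operatorname{dist}(\sigma^n(t),\varphi(I^+))\}$ satisfy (\ref{UI}). By Section 2.1, we can choose $t$ and a curve $L\subset\varphi^{-1}(t)$ which is not slow. For small $c$ we have $L_N=L$, and Lemma \ref{Area} applies.
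\end{proof}

\section{Orbits which stay away from the indeterminacy set}

For a curve $L$, let $\Omega(L)=\bigcap_N\overline{\bigcup_{n\geq N}f^n_\bullet L}$. The following is the main analytic step. Part b) controls the mass which the limit current acquires on $I^-$.

\begin{proposition}\label{Truncate}
Let $e^{h(f)}<r<\lambda$, and let $L$ be a curve which is not slow. Let $b$ be a strictly positive function on the curves of $I^-$, and let $\eta>0$. Then there are positive closed currents $T'\leq T$, supported in $\Omega(L)$, with $\|T\|=1$ and such that:

a) $T'=T$ on $X\setminus I^+$, and $f_\bullet T=rT$ on $X\setminus I^-$;

b) $r\,b(T)\leq b(f_*T')+\eta$.
\end{proposition}
\begin{proof}
\emph{Step 1: the cutoff.} Lemma \ref{Eb}, applied to the curves contracted by $\pi$, shows that $-E_b$ is $\pi$-nef. Choose an exceptional divisor $E_0$ and a number $A_0$ such that $A_0\pi^*H-E_0$ is ample. Put
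$$E=E_b+\frac{\eta}{2A_0}E_0.$$
Then $-E$ is $\pi$-ample, so by the negativity lemma $E$ is effective with support $\mathcal E$. Choose a smooth form $\Theta$ representing $E$ and a number $A$ such that $\omega_Z=A\pi^*\omega-\Theta$ is K\"ahler. Write $[E]-\Theta=dd^c\gamma$ with $\gamma\leq0$. For $t>0$ put
$$u=\max\{1+t\gamma,0\}.$$
This Lipschitz function vanishes near $\mathcal E$. As $t\to0$ it increases to $1$, locally uniformly on $Z\setminus\mathcal E$. We identify $Z\setminus\mathcal E$ with $X\setminus I^+$.

Let $\Sigma$ be the normalization of $L$, and let $\phi_n:\Sigma\to Z$ be the lift of $f^n|_L$. Define $u_n=u\circ\phi_n$, $v_0=1$, $v_{n+1}=u_nv_n$, and
$$R_t=\sum_{n\geq0}r^{-n}(\pi\circ\phi_n)_*(v_n^2),\qquad m_t=\|R_t\|.$$
(Series of this kind, without the cutoff, are used in \cite{DF} to construct eigenclasses.) Lemma \ref{Area}, with constant $\delta_n$, gives $m_t<\infty$. Since $L$ is not slow, $m_t\to\infty$ as $t\to0$. By construction
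\begin{equation}\label{Resolvent}
g_*(u^2R_t)=r(R_t-L).
\end{equation}

\emph{Step 2: the energy identity.} Write $\|dv\|^2=\int_\Sigma dv\wedge d^cv$. Near the support of $u_n$, the function $1+t\gamma\circ\phi_n$ is smooth and its $dd^c$ is $-t\phi_n^*\Theta$. By Stokes' formula,
$$\int_\Sigma d(v_n^2u_n)\wedge d^cu_n=t\int_\Sigma v_n^2u_n\,\phi_n^*\Theta.$$
The integrand on the left equals $dv_{n+1}\wedge d^cv_{n+1}-u_n^2\,dv_n\wedge d^cv_n$. Since $u_n\leq1$,
$$\|dv_{n+1}\|^2\leq\|dv_n\|^2+t\int_\Sigma v_n^2u_n\,\phi_n^*\Theta.$$
As $\Theta\leq A\pi^*\omega$ and $r>1$, this shows that $\sum r^{-n}\|dv_n\|^2$ converges. Multiplying by $r^{-n}$ and summing, we obtain
\begin{equation}\label{Energy}
0\leq(r-1)\sum_nr^{-n}\|dv_n\|^2\leq t\langle uR_t,\Theta\rangle\leq tAm_t.
\end{equation}
We will use both the bound on the energy and the sign of $\langle uR_t,\Theta\rangle$.

\emph{Step 3: the limit.} Fix $\kappa\in(0,1)$ with $A\kappa\leq\eta/2$, and let $w(u)=\min\{u,u^2/\kappa\}$. Then $u^2\leq w(u)\leq u$ and $u-w(u)\leq\kappa$. Consider the current $S_t=w(u)R_t$ on $Z$. By (\ref{Energy}) and the inequality $\Theta\leq A\pi^*\omega$,
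$$\langle S_t,\Theta\rangle\geq-A\kappa m_t,\qquad\text{and so}\qquad\langle S_t,\omega_Z\rangle\leq2Am_t.$$
Along a sequence $t\to0$ we therefore have $R_t/m_t\to T$ and $S_t/m_t\to S$. The current $T$ has mass $1$. It is supported in $\Omega(L)$ because $m_t\to\infty$.

We check that $T$ and $S$ are closed. The current $S_t$ is the sum of the $r^{-n}(\phi_n)_*(\tilde v_n^2)$, where $\tilde v_n=v_n\sqrt{w(u_n)}$. The function $\sqrt w$ is Lipschitz on $[0,1]$, and $v_n\,du_n=dv_{n+1}-u_n\,dv_n$. Hence
$$\|d\tilde v_n\|\leq C_\kappa(\|dv_n\|+\|dv_{n+1}\|).$$
By the Cauchy--Schwarz inequality and (\ref{Energy}), the mass of $dS_t$ is at most
$$C\Big(\sum_nr^{-n}\|d\tilde v_n\|^2\Big)^{1/2}\langle S_t,\omega_Z\rangle^{1/2}=O(\sqrt t\,m_t).$$
So $S$ is closed. The same argument, with $v_n$ in place of $\tilde v_n$, applies to $T$.

Put $T'=\pi_*S\leq T$. By (\ref{Resolvent}) we have $g_*S\geq rT$. Since $u\to1$ locally uniformly outside $\mathcal E$, these two inequalities are equalities outside $I^+$ and $I^-$ respectively. This proves a).

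Finally, $E\cdot S\geq-\eta/2$ and $E_0\cdot S\leq A_0\|T'\|\leq A_0$. Thus $E_b\cdot S\geq-\eta$, and Lemma \ref{Eb} gives
$$r\,b(T)\leq b(g_*S)=b(f_*T')-E_b\cdot S\leq b(f_*T')+\eta.\qedhere$$
\end{proof}

\section{Invariant currents with eigenvalue less than $\lambda$}

In this section we locate the currents which have no mass on curves and satisfy $f_\bullet T=rT$. The first lemma is a version of Xie's recursive inequalities \cite{X}. It has a short proof in our setting.

\begin{lemma}\label{Big}
Let $\alpha>1$ and $1<r<\lambda$. For all large $k$, the class $\alpha^kH_{-k}+r^{-k}H_k-3H$ is big.
\end{lemma}
\begin{proof}
Put $A=\alpha^kH_{-k}+r^{-k}H_k$ and $e_n=H_n\cdot H^2$. Then $A^3\geq3\alpha^{2k}r^{-k}e_{2k}$. By Siu's inequality, $Ce_kH-H_k$ is big for a constant $C$, and so $H_{-k}\cdot H\cdot H_k\leq Ce_ke_{-k}$. Therefore
$$A^2\cdot H\leq\alpha^{2k}e_k+2C\alpha^kr^{-k}e_ke_{-k}+r^{-2k}e_{-k}.$$
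Since $\lambda_2(f)\leq\lambda$, the ratio $A^2\cdot H/A^3$ tends to $0$. Apply Siu's inequality again.
\end{proof}

For a rational function $q$ on $X$, let $\deg q$ be the degree of its polar divisor. Let $\mathcal K$ be the set of those $q$ for which $\deg(q\circ f^n)$ grows subexponentially as $n\to+\infty$. This is a subfield of $\mathbb C(X)$, and $f^*\mathcal K=\mathcal K$.

\begin{lemma}\label{Field}
Either $\mathcal K=\mathbb C$, or $\mathcal K=\varphi^*\mathbb C(B)$ for a rational map $\varphi$ onto a smooth curve $B$, with $\varphi\circ f=\sigma\circ\varphi$ and $\sigma\in\operatorname{Aut}(B)$.
\end{lemma}
\begin{proof}
Choose generators $q_i$ of $\mathcal K$, and a smooth projective model $B$ of $\mathcal K$ on which they define morphisms to $\mathbb P^1$. The sum $D$ of their polar divisors is big and nef. We get a map $\varphi:X\dashrightarrow B$ and a birational map $\sigma$ of $B$. If $d=\dim B\geq1$, then
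$$(f^n)^*\varphi^*D\cdot(\varphi^*D)^{d-1}\cdot H^{3-d}\leq C\,(f^n)^*\varphi^*D\cdot H^2=C\sum_i\deg(q_i\circ f^n).$$
The left side is a fixed positive multiple of $(\sigma^n)^*D\cdot D^{d-1}$. Hence $\lambda_1(\sigma)=1<\lambda$, and $d=1$ by Section 2.1.
\end{proof}

\begin{proposition}\label{Diffuse}
Let $r<\lambda$ be transcendental and sufficiently close to $\lambda$. There is a finite family of non-periodic surfaces whose orbits carry every positive closed current $T$ which has no mass on curves and satisfies $f_\bullet T=rT$. The family is empty if $\mathcal K=\mathbb C$. Otherwise it consists of components of fibers of $\varphi$.
\end{proposition}
\begin{proof}
We require that $r>1$ and that $f^*$ have no eigenvalue on $H^{1,1}(X)$ with modulus in $(1,\lambda/r]$.

\emph{Step 1: finitely many orbits of surfaces.} Apply Lemma \ref{Big} with $\alpha=r$. We get an effective $\mathbb R$-divisor
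$$\Delta\equiv r^kH_{-k}+r^{-k}H_k-3H$$
on a model which resolves $f^{\pm k}$. Its image in $X$ contains finitely many surfaces. Let $T_1$ be the restriction of $T$ to the complement of their full orbits. It is closed and satisfies $f_\bullet T_1=rT_1$.

The strict transform $\widetilde T_1$ has no mass on $\Delta$, and hence $\Delta\cdot\widetilde T_1\geq0$. (If $s$ defines a component of $\Delta$, pair $\widetilde T_1$ with $dd^c\log(|s|^2+\delta)$ and let $\delta\to0$.) On the other hand $H_{\pm k}\cdot\widetilde T_1=r^{\pm k}\|T_1\|$, so $\Delta\cdot\widetilde T_1=-\|T_1\|$. Thus $T_1=0$.

It remains to study a surface $D$ such that $S=T|_D\neq0$. On any desingularization of $D$, the current $S$ lifts to a positive closed $(1,1)$ current with no mass on curves, so its class is nef. If $A$ is a big and nef class on such a desingularization, the Hodge index theorem gives
\begin{equation}\label{Hodge}
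(A^2)(H\cdot S)\leq2(A\cdot H)(A\cdot S).
\end{equation}

\emph{Step 2: $D$ is not periodic.} Suppose $f^p(D)=D$. Put $\rho=r^p$, and let $\mu$ be the dynamical degree of the birational map $f^p|_D$. Take $A=\rho^nH_{-pn}+\rho^{-n}H_{pn}$, restricted to $D$. Then $A\cdot S=2H\cdot S$, so (\ref{Hodge}) gives $A^2\leq4A\cdot H$. Comparing growth rates in $n$, we find $\max\{\rho,\mu\}^2\leq\rho\mu$, that is, $\rho=\mu$. But $\mu$ is algebraic by \cite{DiF}, a contradiction.

\emph{Step 3: $D$ lies in a fiber.} We have
$$H_{-n}\cdot S=r^{-n}\big\|T|_{f^{-n}(D)}\big\|\leq r^{-n}\|T\|.$$
Apply (\ref{Hodge}) with $A=H_{-n}|_D$. Then $A^2=\deg f^{-n}(D)$, and $A\cdot H\leq C\,H_{-n}\cdot H^2$. Thus $\deg f^{-n}(D)$ grows at a rate at most $\lambda/r$. By the choice of $r$, it grows at most polynomially.

The action of $f^*$ on $\operatorname{Pic}(X)$ is annihilated by a monic integer polynomial $\sum a_iz^i$, because this is true on $\operatorname{Pic}^0(X)$ and on the N\'eron--Severi group. Hence $\sum a_if^{-i}(D)$ is the divisor of a rational function $q$. The surfaces $f^{-i}(D)$ are distinct, so $q$ is non-constant and vanishes on one of them. The degrees of $q\circ f^n$ grow at most polynomially, so $q\in\mathcal K$. Therefore $\mathcal K\neq\mathbb C$, and $D$ is a component of a fiber of $\varphi$.
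\end{proof}

For Theorem \ref{Wehler} we need one more consequence of Lemma \ref{Big}.

\begin{lemma}\label{Gap}
Assume that $f$ has no periodic surface. Let $C$ be a curve, and put $a_n=\deg f^n_\bullet C$. If there is $c>0$ such that $a_{n+k}\geq c2^ka_n$ for all $n,k\geq0$, then $C$ is not slow.
\end{lemma}
\begin{proof}
The curves $C_n=f^n_\bullet C$ are distinct. For a surface $D$ and $j\geq1$, the set $D\cap f^{-j}(D)$ contains only finitely many curves. Hence the set of $n$ with $C_n\subset D$ has density zero.

Let $1<r<\lambda$, and apply Lemma \ref{Big} with $\alpha=3/2$ and with $k$ so large that $c2^k\geq\alpha^k$. Outside a set of $n$ of density zero we get
$$\alpha^ka_{n-k}+r^{-k}a_{n+k}\geq3a_n,$$
and hence $a_{n+k}\geq r^ka_n$. For the remaining $n$ we have $a_{n+k}\geq a_n$. Thus $\limsup a_n^{1/n}\geq r$.
\end{proof}

\section{Proofs of the main results}

\subsection{A criterion for the entropy formula}

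\begin{proposition}\label{Criterion}
Let $\mathcal S$ be a set of curves which contains all slow curves of $\mathcal O(f)$. Assume that there are a function $b$ on $\mathcal S$ and constants $c>0$ and $0<r_0<\lambda$ such that, for every $C\in\mathcal S$,
$$b(C)\geq c\deg C,\qquad b(f^k_\bullet C)=O(r_0^k),\qquad b(f_*C)\leq r_0\,b(C).$$
Then $h(f)=\log\lambda$.
\end{proposition}
\begin{proof}
Suppose $h(f)<\log\lambda$. Choose $r>\max\{r_0,e^{h(f)}\}$ as in Proposition \ref{Diffuse}.

We first find a curve $L$, not slow, such that $\Omega(L)$ meets each iterate of each surface of that proposition in a set of dimension at most $1$. If $\mathcal K=\mathbb C$ there are no such surfaces, and we take a very general intersection of two hyperplane sections.

Otherwise, $B=\mathbb P^1$. Indeed, if $B$ had positive genus then $\varphi$ would be holomorphic and Lemma \ref{Fibered} would apply. Let $X_t$ be the members of the pencil $\varphi$. For very general $t$, take a curve $L\subset X_t$ which is not slow. Then $\Omega(L)$ lies in the union of the $X_{t'}$, where $t'$ runs over the limit set of the sequence $\sigma^n(t)$. There are two cases.
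\begin{itemize}
\item If $\sigma$ is not conjugate to an irrational rotation, this limit set is a periodic orbit. So $\Omega(L)$ lies in finitely many periodic surfaces.
\item If $\sigma$ is conjugate to an irrational rotation, the limit set is the invariant circle through $t$. We choose this circle to avoid the finitely many values of $\varphi$ given by Proposition \ref{Diffuse}.
\end{itemize}
In both cases $L$ has the required property.

Let $\eta>0$. Apply Proposition \ref{Truncate} to $L$, with the function on the curves of $I^-$ which equals $b$ on $\mathcal S$ and $\eta$ elsewhere. The part $T_0$ of $T$ with no mass on curves satisfies $f_\bullet T_0=rT_0$. It vanishes by Proposition \ref{Diffuse} and the choice of $L$. So $T$ is a sum of curves.

If $f_\bullet C'=C$ then $T_{C'}=rT_C$. Since $T$ has finite mass, the backward orbit of every curve of $T$ ends in $I^-$. Hence
$$T=\sum_{k\geq0}r^{-k}f^k_\bullet(T|_{I^-}).$$
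This series has finite mass and $r<\lambda$, so all its curves are slow, and therefore lie in $\mathcal S$. The first two hypotheses now give $c\leq b(T)<\infty$.

For $C\not\subset I^-$ we have $rT_C=(f_*T')_C$. The coefficients of $f_*T'$ along the curves of $I^-$ are bounded independently of $\eta$, by Lemma \ref{Dominate}. Proposition \ref{Truncate} b) and the third hypothesis therefore give
$$r\,b(T)\leq b(f_*T')+K'\eta\leq r_0\,b(T')+K'\eta\leq r_0\,b(T)+K'\eta,$$
with $K'$ independent of $\eta$. Thus $(r-r_0)c\leq K'\eta$, which is false for small $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

Under c), every $C\in\mathcal O(f)$ is disjoint from $I^+$. Then $f_*C=f_\bullet C$ by Lemma \ref{Eb}, so all the $m_n(C,\Gamma)$ in b) vanish.

Suppose that b) fails for $C$ and $\Gamma$, and take $P$ from Lemma \ref{Dominate}. The means $\frac1N\sum_{n=1}^N\lambda^{-n}f^n_*P$ have bounded mass, and one of their cluster points dominates a positive multiple of $\Gamma$. By the continuity of $f_*$, this cluster point is a Green current. Hence a) implies b).

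Now assume b). Every $C\in\mathcal O(f)$ can be written in a unique way as $f^{a}_\bullet\Gamma$ with $\Gamma\subset I^-$, and we put $a(C)=a$. Let $\mathcal S$ be the set of slow curves in $\mathcal O(f)$. Since $I^-$ has finitely many components, there is $s\in(1,\lambda)$ such that $\deg C=o(s^{a(C)})$ on $\mathcal S$. Put $b(C)=s^{a(C)}$ for $C\in\mathcal S$.

By induction on $M$,
\begin{equation}\label{Expand}
f^M_*C=f^M_\bullet C+\sum_{n=1}^M\sum_{\Gamma\subset I^-}m_n(C,\Gamma)\,f^{M-n}_\bullet\Gamma.
\end{equation}
Therefore, for $C\in\mathcal S$,
$$\frac{b(f^M_*C)}{\lambda^Mb(C)}\leq\Big(\frac s\lambda\Big)^M+\frac1{b(C)}\sum_{n=1}^M\sum_{\Gamma\subset I^-}\Big(\frac s\lambda\Big)^{M-n}\frac{|m_n(C,\Gamma)|}{\lambda^n}.$$
By Lemma \ref{Dominate}, the last term is $O(\deg C/b(C))$ uniformly in $M$. So it is at most $1/4$ for all $C$ outside a finite set which does not depend on $M$. By b), its sum over this finite set tends to $0$ in Ces\`aro mean with respect to $M$. We can thus choose $M$ such that $s^M\leq\lambda^M/4$ and
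$$b(f^M_*C)\leq\tfrac12\lambda^Mb(C)\qquad\text{for all }C\in\mathcal S.$$

We apply Proposition \ref{Criterion} to $F=f^M$, with $r_0=\lambda^M/2$. A curve of $\mathcal O(F)$ cannot have an infinite backward orbit under $f_\bullet$, so $\mathcal O(F)\subset\mathcal O(f)$. A curve which is slow for $F$ is slow for $f$. Thus $\mathcal S$ contains the slow curves of $\mathcal O(F)$. Finally, $F_\bullet C$ is either zero or a component of $F_*C$, so (\ref{Expand}) gives $b(F^k_\bullet C)\leq s^{Mk}b(C)$. We conclude that $h(F)=M\log\lambda$, and hence $h(f)=h_{top}(f)=\log\lambda$. \qed

\subsection{Proof of Theorem \ref{Wehler}}

Let $x_1,\dots,x_4$ be the coordinates, let $\xi_i$ be the class of a fiber of $x_i$, and put $d_i(C)=\xi_i\cdot C$. The $\xi_i$ form a basis of $\operatorname{Pic}(X)$. By \cite{CO}, the birational group of $X$ is generated by the involutions $\sigma_i$ which change only $x_i$. The map $\sigma_i^*$ fixes $\xi_j$ for $j\neq i$, and sends $\xi_i$ to $2\sum_{j\neq i}\xi_j-\xi_i$.

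Write the equation of $X$ as a quadratic polynomial in $x_i$. Its three coefficients vanish together at $48$ points of $(\mathbb P^1)^3$. The lines over these points form the indeterminacy set of $\sigma_i$, and we call them the \emph{flopping curves of type $i$}. Blowing them up resolves $\sigma_i$, which then exchanges the two rulings of each exceptional divisor $E_\Gamma\simeq\mathbb P^1\times\mathbb P^1$. Lemma \ref{Eb} gives $\sigma_{i*}\Gamma=-\Gamma$ for $\Gamma$ of type $i$. For any other curve $C$ it gives
\begin{equation}\label{Flop}
\begin{split}
\sigma_{i*}C&=\sigma_{i\bullet}C+\sum_\Gamma e_\Gamma(C)\,\Gamma,\\
d_i(\sigma_{i\bullet}C)&=2\sum_{j\neq i}d_j(C)-d_i(C)-\sum_\Gamma e_\Gamma(C).
\end{split}
\end{equation}
Here $\Gamma$ runs over the flopping curves of type $i$, and $e_\Gamma(C)\geq0$ is the intersection number of $E_\Gamma$ with the strict transform of $C$. For $j\neq i$ the coordinate $x_j$ is constant on $\Gamma$, so $e_\Gamma(C)\leq d_j(C)$ whenever $d_j(C)>0$.

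\begin{lemma}\label{Separate}
Let $C$ be obtained from a flopping curve of type $i$ by successive strict transforms under the $\sigma_j$. Then $C$ meets at most two flopping curves, and they are of type $i$.
\end{lemma}
\begin{proof}
Fix $n$. Say that $\Gamma'$ is reached from $\Gamma$ if there are points $p_0\in\Gamma,p_1,\dots,p_n\in\Gamma'$ of $X$ such that consecutive points differ in at most one coordinate. This is a closed algebraic condition. It thus suffices to find, for each $n$, one $X$ on which at most two flopping curves are reached from each $\Gamma$, both of the same type as $\Gamma$.

Let $Q$ be a general form of multidegree $(1,1,1,1)$. Writing $Q=ax_i+b$, the lines in the $x_i$ direction contained in $\{Q=0\}$ are parametrized by the smooth curve $B_i=\{a=b=0\}\subset(\mathbb P^1)^3$. Each line in these four families meets only finitely many others. So the pairs of distinct lines which are joined by a chain of such lines form countably many families of dimension at most $1$.

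Let $G$ be a form of multidegree $(2,2,2,2)$. Call one of these lines \emph{special} if $G$ restricts to a square on it. The discriminant of $G$ in $x_i$ has degree $24$ on $B_i$, and its zeros are simple for general $G$. For two distinct lines, being both special is a condition of codimension $2$ on $G$. Hence, for very general $G$, no two distinct special lines are joined by a chain.

Now consider $X_\epsilon=\{Q^2+\epsilon^2G=0\}$. With $(a,b)=\epsilon(a',b')$, its flopping curves of type $i$ are given by the identity $(a'x_i+b')^2=-G$ of polynomials in $x_i$. At $\epsilon=0$ this system has two non-degenerate solutions for each special line. Thus, as $\epsilon\to0$, the $48$ flopping curves of type $i$ converge in pairs to the $24$ special lines.

If two distinct points of $\{Q=0\}$ differ in only one coordinate, then the line through them lies in $\{Q=0\}$. So if $\Gamma'$ is reached from $\Gamma$ for arbitrarily small $\epsilon$, their limits are joined by a chain, and hence are equal.
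\end{proof}

\emph{Step 1: reductions.} We may assume $\lambda>1$, and we prove that $h(f)=\log\lambda$. Since $h$ is invariant under conjugation, we may assume that $f$ is a cyclically reduced word in the $\sigma_i$. We list its letters in the order in which they are applied. If $\sigma_i$ does not occur, then $f$ preserves $x_i$ and Lemma \ref{Fibered} applies. So assume that all four letters occur.

Then $f$ has no periodic surface. Indeed, an effective class $\sum a_j\xi_j$ satisfies $a_i+a_j\geq0$ for $i\neq j$. The map $\sigma_i$ replaces $a_i$ by $-a_i$ and $a_j$ by $a_j+2a_i$, so it changes $\sum a_j$ by $4a_i$. If this change is non-negative at one letter, then it is non-negative at the next one. For a periodic class all changes must therefore vanish, and so the class is zero.

\emph{Step 2: growing curves.} Let $\Gamma$ be a flopping curve of type $i$, and put $\Gamma_j=\sigma_{j\bullet}\Gamma$ for $j\neq i$. By (\ref{Flop}) and Lemma \ref{Separate}, the curve $\Gamma_j$ has $(d_i,d_j)=(1,2)$. So $\Gamma+\Gamma_j$ is a whole fiber of the projection to the two remaining coordinates. It follows that
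\begin{equation}\label{Rules}
\sigma_{i*}\Gamma=-\Gamma,\qquad\sigma_{i*}\Gamma_j=\Gamma_j+2\Gamma,\qquad\sigma_{j*}\Gamma=\Gamma_j,\qquad\sigma_{j*}\Gamma_j=\Gamma.
\end{equation}
For $l\neq i,j$, the cycle $\sigma_{l*}\Gamma_j$ is a curve with $(d_i,d_j,d_l)=(1,2,6)$. We call \emph{growing} these curves, together with their successive strict transforms along any reduced continuation of the word. Let $\mathcal G_m$ be the set of growing curves for which the last letter applied is $m$.

We claim that a curve in $\mathcal G_m$ has at least three non-zero degrees, and that $d_m$ is strictly the largest. Suppose this holds for $C\in\mathcal G_j$, and let $m\neq j$. Choose $n\neq j,m$ with $d_n(C)>0$. By Lemma \ref{Separate}, the sum of the $e_\Gamma(C)$ over the flopping curves of type $m$ is at most $2d_n(C)$. Then (\ref{Flop}) gives
$$d_m(\sigma_{m\bullet}C)\geq2d_j(C)-d_m(C)>d_j(C),$$
which proves the claim.

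Suppose in addition that $C$ comes from a curve of $\mathcal G_l$ with $l\neq m$, and that $m$ is not the type $i$ of the original flopping curve. Then all these $e_\Gamma(C)$ vanish and $d_l(C)\geq d_m(C)$, so $d_m(\sigma_{m\bullet}C)\geq2d_j(C)$. Three consecutive distinct letters $l,j,m$ with $m\neq i$ occur in every period of our word. Indeed, a letter which never ends such a triple occupies every second place, and at most one letter can do so. Thus the largest degree of a growing curve at least doubles in each period after the first. By Lemma \ref{Gap}, if $j$ is the last letter of $f$, then no curve of $\mathcal G_j$ is slow.

\emph{Step 3: positivity.} Let $\mathcal C_m$ be the cone of effective cycles generated by
\begin{itemize}
\item the curves of $\mathcal G_m$;
\item $\Gamma$ and $\Gamma+\Gamma_j$, for $\Gamma$ of type $m$ and $j\neq m$;
\item $\Gamma_m$ and $\Gamma+\Gamma_m$, for $\Gamma$ not of type $m$.
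\end{itemize}
Applying (\ref{Flop}) and (\ref{Rules}) to the generators gives two facts. First, $\sigma_{m*}\mathcal C_j\subset\mathcal C_m$ for $m\neq j$. Second, if $l,j,m$ are distinct, then $\sigma_{m*}\sigma_{j*}$ sends every non-zero element of $\mathcal C_l$ to a cycle with a growing component.

Conjugate $f$ so that its word begins with $m$ and ends with $l,j$, where $l,j,m$ are distinct. Put $F=f^2$. Let $\mathcal S$ be the finite set consisting of
\begin{itemize}
\item $\Gamma$ and $\Gamma_l$, for $\Gamma$ of type $j$;
\item $\Gamma$ and $\Gamma_j$, for $\Gamma$ of type $l$;
\item $\Gamma_j$, for $\Gamma$ of the other two types.
\end{itemize}
By (\ref{Rules}), these are the only non-growing curves which can appear after the letters $l,j$. Hence $\mathcal O(F)\subset\mathcal S\cup\mathcal G_j$, and $F_*$ preserves the span of $\mathcal S\cup\mathcal G_j$. By Step 2, the set $\mathcal S$ contains all slow curves of $\mathcal O(F)$.

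By (\ref{Rules}) again, $\sigma_{m*}\mathcal S\subset\mathcal C_m$. The two facts above now show that $F^n_*C$ is effective for all $C\in\mathcal S\cup\mathcal G_j$ and $n\geq0$, and that $F_*C$ has a growing component.

\emph{Step 4: conclusion.} By Section 2.1, the limit $\theta(C)=\lim\lambda^{-2n}\deg F^n_*C$ exists and is linear in $C$. It satisfies $\theta\circ F_*=\lambda^2\theta$, and it is non-negative on $\mathcal S\cup\mathcal G_j$. It is positive on $\mathcal G_j$: if $\theta(C)=0$, then $\deg F_*^nC$ grows at a rate less than $\lambda^2$, and so $C$ is slow because $F^n_\bullet C\leq F^n_*C$.

Let $b$ be the restriction of $\theta$ to $\mathcal S$. For $C\in\mathcal S$, the growing component of $F_*C$ gives
$$0\leq b(F_*C)<\theta(F_*C)=\lambda^2b(C).$$
Since $\mathcal S$ is finite, Proposition \ref{Criterion} applies to $F$. Thus $h(f)=h_{top}(f)=\log\lambda$. \qed

\subsection{Proof of Theorem \ref{Zero}}

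\emph{Step 1: the threefold.} We use a result of Bedford--Kim \cite[Theorem 1, with $n=2$, $k=4$]{BK}. The map $\tau(x,y)=(y,-x+y^{-4})$ is an automorphism of a surface $Y$ obtained from $\mathbb P^2$ by successive point blowups, all over the line at infinity. Its dynamical degree is $2+\sqrt3$, and it preserves the strict transform $\Lambda$ of that line. The map $f$ is birationally conjugate to the automorphism $G=(\tau,t+1)$ of $Y\times\mathbb P^1$. Hence $\lambda_1(f)=\lambda_2(f)=2+\sqrt3$.

Embed $\mathbb C^3$ in $\mathbb P^3$ by $(x,y,t)\mapsto[x:y:1:t]$, and blow up the base line $\ell$ of the pencil of planes $t=\mathrm{const}$. The result is a $\mathbb P^2$-bundle over $\mathbb P^1$ which equals $\mathbb P^2\times\mathbb C$ over $t\neq\infty$. Then blow up successively the closures of the curves $\{p\}\times\mathbb C$, where $p$ runs over the centers of $Y\to\mathbb P^2$. Each of these closures is a section of a smooth fibration and lies over $\ell$. We obtain a threefold $X$ which is smooth over $\mathbb P^1$, with irreducible fiber $X_\infty$, and with $X\setminus X_\infty=Y\times\mathbb C$.

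The map $f$ is an automorphism of $X\setminus X_\infty$. At a general point of $X_\infty$ we have the coordinates $(y/x,1/x,t/x)$. They identify $X_\infty$ birationally with the exceptional divisor of the blowup of $Y\times\mathbb P^1$ along $\Lambda\times\{\infty\}$. Since $G$ preserves this curve, $f$ maps $X_\infty$ birationally to itself. So $f$ is a pseudo-automorphism.

Let $\psi:Y\times\mathbb P^1\dashrightarrow X$ be the natural map. It is holomorphic near $\mathbb C^2\times\{\infty\}$, and it sends this set to the single point $o=[0:0:0:1]$. The pullback by $\psi$ of a general hyperplane section of $X$ therefore restricts on $Y\times\{\infty\}$ to a divisor $D$ supported in $Y\setminus\mathbb C^2$. This divisor does not depend on the hyperplane, because the components of $Y\setminus\mathbb C^2$ form a basis of $\operatorname{Pic}(Y)$.

\emph{Step 2: orbits over $t=\infty$.} Consider the closure in $Y\times\mathbb P^1\times X^N$ of the graph of $(\psi\circ G^n)_{0\leq n<N}$. Let $W_N$ be its fiber over $t=\infty$, and let $W_N'$ be the image of $W_N$ in $X^N$. Both are fibers of maps from irreducible threefolds onto $\mathbb P^1$, so both have pure dimension $2$.

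Every invariant probability measure on $\widehat X$ is carried by sequences over $t=\infty$. The first $N$ terms of such a sequence give a point of $W'_N$. By the variational principle, it suffices to show the following: for each $\epsilon>0$, the size of an $\epsilon$-separated subset of $W_N'$, for the maximum distance, is $e^{o(N)}$.

Fix an integer $k$. Let $C_1,\dots,C_e$ be the non-periodic components of $Y\setminus\mathbb C^2$. Let $\Phi$ be the union of the finite sets $C_i\cap\tau^{-j}(C_i)$, for $1\leq j\leq k$. Let $A$ be the union of the orbits of the periodic components of $Y\setminus\mathbb C^2$ and of the orbits of the periodic points in $\Phi$. It is a $\tau$-invariant algebraic set.

The orbit of a point outside $A$ meets $\Phi$ at most $\#\Phi$ times. So among its first $N$ points, at most $eN/k+O(1)$ lie outside $\mathbb C^2$. Consequently, on a component of $W_N$ which does not lie over $A$, all but $eN/k+O(1)$ of the $N$ coordinates in $X$ equal $o$. The images of all these components together contain at most $O(e^{c_kN})$ points which are $\epsilon$-separated, where $c_k\to0$ as $k\to\infty$.

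\emph{Step 3: the components over $A$.} Let $W_N^A$ be the sum of the components of $W_N$ which lie over $A$. The class $H_a$ is the pullback of $H$ from the $a$-th factor $X$. We claim that $H_a\cdot H_b\cdot W_N^A$ is bounded independently of $a,b,N$.

Put $D_a=\tau^{-a}(D)$. General members of $|H_a|$ and $|H_b|$ meet the fiber over a general $t$ in $D_a\cdot D_b$ points. If $p$ is an isolated point of $D_a\cap D_b$, then exactly $(D_a\cdot D_b)_p$ of these points tend to $p$ as $t\to\infty$. Hence
\begin{equation}\label{Local}
H_a\cdot H_b\cdot W_N^A\leq D_a\cdot D_b-\sum_{p\notin A,\ p\text{ isolated}}(D_a\cdot D_b)_p.
\end{equation}
This proves the claim when $n=b-a$ is bounded.

Write $D=D'+D''$, where $D'$ collects the periodic components. For large $|n|$, the divisors $D''$ and $\tau^{-n}(D'')$ have no common component. The terms of $D_a\cdot D_b$ which involve $D'$ take only finitely many values, and all iterates of $D'$ lie in $A$. So the right side of (\ref{Local}) is
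$$O(1)+\sum_{p\in A\cap D''}\big(D''\cdot\tau^{-n}(D'')\big)_p.$$
The set $A\cap D''$ is finite. A non-periodic point of it contributes for only finitely many $n$. At a periodic point we use Arnold's theorem, in the form \cite[Corollary 1]{SY}: the finite intersection multiplicities of a germ of variety with the iterates of another one, under an invertible holomorphic germ, are bounded. This proves the claim.

Summing over $a$ and $b$, we see that the image of $W_N^A$ in $X^N$ has volume $O(N^2)$. By Lelong's inequality, as in Gromov's argument \cite{G1}, its two-dimensional components contain only $O(N^2)$ points which are $\epsilon$-separated. Every component of $W_N'$ is two-dimensional and is the image of a component of $W_N$. Together with Step 2, this bounds the entropy at scale $\epsilon$ by $c_k$. Letting $k\to\infty$, we get $h_{top}(f)=0$. \qed

\section{Some remaining questions}

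Theorems \ref{Main} and \ref{Wehler} give invariant measures whose entropies tend to $\log\lambda$. They do not show that this value is attained, and they do not construct the product $T^+\wedge T^-$.

{\bf Question 1.} Under condition a) of Theorem \ref{Main}, is there a measure of maximal entropy of the form $T^+\wedge T^-$?

The map in Theorem \ref{Zero} preserves a pencil of rational surfaces, and on the model $Y\times\mathbb P^1$ its entropy is $\log\lambda$. On the other hand, if $\lambda_1(f)=\lambda_2(f)$ and (\ref{GY}) fails, then Theorem \ref{Main} shows that both $f$ and $f^{-1}$ have Green currents with mass on curves.

{\bf Question 2.} Can (\ref{GY}) fail on a Calabi--Yau threefold, or for a pseudo-automorphism with no invariant fibration?

\begin{thebibliography}{DiF}
\bibitem[BCK]{BCK} E. Bedford, S. Cantat and K. Kim, \emph{Pseudo-automorphisms with no invariant foliation}, J. Mod. Dyn. 8 (2014).
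\bibitem[BD]{BD} E. Bedford and J. Diller, \emph{Energy and invariant measures for birational surface maps}, Duke Math. J. 128 (2005).
\bibitem[BK]{BK} E. Bedford and K. Kim, \emph{Continuous families of rational surface automorphisms with positive entropy}, Math. Ann. 348 (2010); arXiv:0804.2078.
\bibitem[BS]{BS} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\mathbb C^2$. III}, Math. Ann. 294 (1992).
\bibitem[CO]{CO} S. Cantat and K. Oguiso, \emph{Birational automorphism groups and the movable cone theorem for Calabi--Yau manifolds of Wehler type via universal Coxeter groups}, Amer. J. Math. 137 (2015).
\bibitem[DF]{DF} N.-B. Dang and C. Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. 194 (2021).
\bibitem[DV]{DV} H. De Th\'elin and G. Vigny, \emph{Entropy of meromorphic maps and dynamics of birational maps}, M\'em. Soc. Math. Fr. 122 (2010).
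\bibitem[DiF]{DiF} J. Diller and C. Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. 123 (2001).
\bibitem[DN]{DN} T.-C. Dinh and V.-A. Nguy\^en, \emph{Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86 (2011).
\bibitem[DS1]{DS1} T.-C. Dinh and N. Sibony, \emph{Regularization of currents and entropy}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).
\bibitem[DS2]{DS2} T.-C. Dinh and N. Sibony, \emph{Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle}, Ann. of Math. 161 (2005).
\bibitem[Du]{Du} R. Dujardin, \emph{Laminar currents and birational dynamics}, Duke Math. J. 131 (2006).
\bibitem[Fr]{Fr} S. Friedland, \emph{Entropy of holomorphic and rational maps: a survey}, MSRI Publ. 54 (2007).
\bibitem[G1]{G1} M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. 49 (2003).
\bibitem[G2]{G2} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987).
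\bibitem[Gu]{Gu} V. Guedj, \emph{Entropie topologique des applications m\'eromorphes}, Ergodic Theory Dynam. Systems 25 (2005).
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[LZ]{LZ} M. Luo and Q. Zhou, \emph{Measures of maximal entropy for meromorphic maps on compact K\"ahler manifolds}, arXiv:2610.28617.
\bibitem[SY]{SY} A. L. Seigal and S. Yakovenko, \emph{Local dynamics of intersections: V. I. Arnold's theorem revisited}, Israel J. Math. 201 (2014); arXiv:1303.0472.
\bibitem[T1]{T1} T. T. Truong, \emph{Some dynamical properties of pseudo-automorphisms in dimension $3$}, Trans. Amer. Math. Soc. 368 (2016); arXiv:1304.4100.
\bibitem[T2]{T2} T. T. Truong, \emph{The simplicity of the first spectral radius of a meromorphic map}, Michigan Math. J. 63 (2014).
\bibitem[W]{W} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.
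\bibitem[X]{X} J. Xie, \emph{Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.
\bibitem[Y]{Y} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).
\end{thebibliography}

\end{document}
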